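\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath}

\title{Reed's conjecture up to a polylogarithmic error\\ for graphs with large cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\DEF}[1]{{\em #1\/}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\maketitle

\begin{abstract}
Let $G$ be a graph with maximum degree $\Delta$ and clique number $\omega$.
Reed conjectured that $\chi(G)\le\lceil\frac12(\Delta+\omega+1)\rceil$.
It is proved that
$\chi(G)\le\frac12(\Delta+\omega)+O\big((\Delta/\omega)^2\log^2\Delta\big)$.
Thus, when the clique number is at least a fixed positive fraction of the
maximum degree, the conjecture holds up to an additive term $O(\log^2\Delta)$,
whatever the order of the graph. It is also proved that
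$\chi(G)\le\frac12(\Delta+\omega)+O(\sqrt\Delta\,\log\Delta)$ for all values
of $\omega$. Both bounds are best possible up to their error terms.
\end{abstract}

\section{Introduction}

Graphs in this paper are finite and simple, and logarithms are to base $2$.
We write $\chi(G)$, $\omega(G)$ and $\Delta(G)$ for the chromatic number,
the clique number and the maximum degree of $G$, and we omit $G$ when it is
understood. The set of vertices with a neighbor in $X\subseteq V(G)$ is
denoted by $N(X)$.

The chromatic number lies between $\omega$ and $\Delta+1$. Reed suggested that,
up to rounding, it always lies in the lower half of this interval.

\begin{conjecture}[Reed \cite{R}]
\label{conj:Reed}
Every graph satisfies $\chi\le\big\lceil\frac12(\Delta+\omega+1)\big\rceil$.
\end{conjecture}

If each vertex of a $5$-cycle is replaced by a clique of order $k$, the resulting
graph has $\Delta=3k-1$, $\omega=2k$ and $\chi=\lceil 5k/2\rceil$. So the
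conjectured bound cannot be improved.

Several relaxations are known to be true. Fajtlowicz \cite{F} proved the
corresponding lower bound on the independence number, and Molloy and Reed
\cite{MR} proved the bound for the fractional chromatic number.
Dvo\v{r}\'ak and Mohar \cite{DM} relaxed the clique number instead. They showed
that $\chi(G)\le\frac45\omega(G')+\frac15\Delta(G)+1$ for some graph $G'$ with
the same degree sequence as $G$. Here we look for the clique in $G$ itself.

Conjecture~\ref{conj:Reed} holds for claw-free graphs (King and Reed \cite{KR}).
For general graphs, Reed \cite{R} showed that there is $\alpha>0$ such that
\begin{equation}
\label{eq:convex}
  \chi\le\big\lceil(1-\alpha)(\Delta+1)+\alpha\,\omega\big\rceil .
\end{equation}
For large $\Delta$, one can take $\alpha=\frac1{26}$ (Bonamy, Perrett and Postle
\cite{BPP}), $\alpha=\frac1{13}$ (Delcourt and Postle \cite{DP}), and
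$\alpha=0.119$ (Hurley, de Joannis de Verclos and Kang \cite{HJK}). Kelly and
Postle \cite{KP} obtained a local version. These bounds exceed the conjectured
one by a constant multiple of $\Delta-\omega$.

Our main result (Theorem~\ref{thm-main}) is that
\begin{equation}
\label{eq:main}
  \chi\le\tfrac12(\Delta+\omega)+O\Big(\big(\tfrac{\Delta}{\omega}\big)^2\log^2\Delta\Big).
\end{equation}
For every fixed $\varepsilon>0$, graphs with $\omega\ge\varepsilon\Delta$
therefore satisfy Conjecture~\ref{conj:Reed} up to $O(\log^2\Delta)$ colors.
This range contains the tight examples above. For smaller cliques, a simpler
case of the same argument gives (Theorem~\ref{thm-all})
$$
  \chi\le\tfrac12(\Delta+\omega)+O\big(\sqrt\Delta\,\log\Delta\big),
$$
and so (\ref{eq:convex}) holds with $\alpha=\frac12-o(1)$
(Corollary~\ref{cor-convex}). We do not remove the error terms, so
Conjecture~\ref{conj:Reed} in its exact form is not settled here.

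The proof starts by coloring as many vertices as possible with slightly more
than $\frac12(\Delta+\omega)$ colors. An uncolored vertex then sees more than
$\omega$ colors exactly once, and it may take any of them from the neighbor
that has it. We use such moves to spread out the uncolored vertices until a few
new colors suffice for them. To get an error as small as in (\ref{eq:main}), we
have to control very long sequences of moves, in which colors repeat.
This is done in Sections~\ref{sect:walks} and~\ref{sect:paths}.

Some ingredients come from earlier work. The count of colors that are seen once
is the one behind the bounds in \cite{F,MR}, and related recoloring arguments
appear in Rabern's work \cite{Ra}. Our use of random sets of colors to find
rainbow paths is inspired by Alon, Buci\'c, Sauermann, Zakharov and Zamir
\cite{ABSZZ}. The extremal argument in Section~\ref{sect:main} adapts the
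alternating trees of Haxell \cite{H}, arranged in growing layers as by
Annamalai \cite{An}.

\section{Preliminary results}
\label{sect:prelim}

Until the end of the proof of Lemma~\ref{lemma-settle}, $G$ is a graph with
clique number $\omega$ and sufficiently large maximum degree $\Delta$, and $q$
is an integer. We put
$$
  \sigma=2q-\Delta-2,\qquad s=\sigma-\omega,\qquad T=\lceil\log(4\Delta)\rceil ,
$$
and we assume that
\begin{equation}
\label{eq:standing}
  0<\sigma\le\Delta \quad\hbox{and}\quad s\sigma\ge1000\Delta .
\end{equation}
In particular, $0<s\le\sigma$ and $\sigma^2\ge1000\Delta$.

A \DEF{partial $q$-coloring} is a proper coloring of an induced subgraph of $G$
with colors from $\{1,\dots,q\}$. It is \DEF{maximum} if it colors as many
vertices as possible. Let $\varphi$ be a maximum partial $q$-coloring. Its
uncolored vertices are called \DEF{holes}, and we assume that the set $U$ of
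holes is nonempty. The \DEF{label} $\varphi(x)$ of a colored vertex is its color,
while each hole gets a new label of its own. Let $\Lambda$ consist of the $q$
colors and the labels of the holes. The \DEF{classes} of a set of vertices are
the parts of its partition by labels.

There is an \DEF{arc} $x\to u$ if $u$ is a colored neighbor of $x$ and no other
neighbor of $x$ has color $\varphi(u)$. The \DEF{color} of this arc is
$\varphi(u)$. The arcs leaving $x$ have distinct colors, and their number is
denoted by $d^+(x)$. No arc enters a hole. Two arcs \DEF{clash} if they have the
same head, or if they have the same color and their tails are adjacent in $G$.
An arc clashes with at most $2\Delta$ arcs, including itself. All paths below are
directed paths formed by arcs. To \DEF{shift} a path that starts at a hole, we
give the tail of each of its arcs the color of that arc, and we uncolor its last
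vertex.

\begin{lemma}
\label{lemma-shift}
Consider vertex-disjoint paths that start at holes, such that no two distinct
arcs in their union clash. Shifting all of them gives a maximum partial\/
$q$-coloring. Colors that do not occur on the paths keep their color classes.
\end{lemma}

\begin{proof}
Let $x\to u$ be an arc of color $a$ on one of the paths. The only neighbor of $x$
that had color $a$ is $u$, and it loses this color. No neighbor of $x$ receives
$a$, since there is no clash. So the new coloring is proper, and the number of
holes is unchanged.
\end{proof}

A \DEF{rainbow path} is a path that starts at a hole and whose vertices have
distinct labels. Rainbow paths with disjoint sets of labels satisfy the
assumptions of Lemma~\ref{lemma-shift}. For $A\subseteq\Lambda$, let $r(x,A)=1$
if there is a rainbow path ending at $x$ on which all vertices other than $x$
have labels in $A$, and let $r(x,A)=0$ otherwise. This function is nondecreasing
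in $A$, and it is identically $1$ when $x$ is a hole.

Let $A_p$ contain each label independently with probability $p$. Choose $p$
uniformly from $[0,\frac1{100}]$ and define, for $a\in\Lambda$,
$$
  \rho(x)=\E\,r(x,A_p),\qquad
  I_a(x)=\E\big[r(x,A_p\cup\{a\})-r(x,A_p\setminus\{a\})\big].
$$
Note that $I_a(x)\ge0$, with equality if $x$ is a hole.

\begin{lemma}
\label{lemma-infl}
For every vertex $x$ we have $\sum_{a\in\Lambda}I_a(x)\le100$. For every arc
$x\to u$,
$$
  \rho(x)-\rho(u)\le I_{\varphi(u)}(x)+I_{\varphi(x)}(u).
$$
\end{lemma}

\begin{proof}
For fixed $p$, the Margulis--Russo formula \cite{Ru} states that
$$
  \frac{d}{dp}\,\E\,r(x,A_p)=
  \sum_{a\in\Lambda}\E\big[r(x,A_p\cup\{a\})-r(x,A_p\setminus\{a\})\big].
$$
Averaging over $p\in[0,\frac1{100}]$ gives the first claim.

Let $a=\varphi(u)$ and $c=\varphi(x)$, so $a\ne c$. A rainbow path to $x$ that
avoids the color $a$ extends to a rainbow path to $u$. Hence
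$r(x,A\setminus\{a\})\le r(u,A\cup\{c\})$ for every $A$. In expectation, the
left side is at least $\rho(x)-I_a(x)$ and the right side is at most
$\rho(u)+I_c(u)$.
\end{proof}

A vertex $x$ is \DEF{rich} if $\rho(x)\ge\frac45$. All holes are rich. By
monotonicity, a rich vertex $x$ has $r(x,A_{1/100})=1$ with probability at
least~$\frac45$. Let $n_a(x)$ be the number of neighbors of $x$ of color $a$.

\begin{lemma}
\label{lemma-degree}
If $x$ is rich, then $n_a(x)\ge1$ for every color $a\ne\varphi(x)$, and
$$
  d^+(x)\ge\sigma+\sum_{a=1}^q\max(n_a(x)-2,0).
$$
\end{lemma}

\begin{proof}
Let $a\ne\varphi(x)$. With positive probability, $r(x,A_{1/100})=1$ and
$a\notin A_{1/100}$. So some rainbow path to $x$ avoids $a$. If $n_a(x)=0$, we
could shift this path and then color $x$ with $a$, contradicting the maximality
of $\varphi$. Counting the colored neighbors of $x$ now gives
$\Delta\ge2(q-1)-d^+(x)+\sum_a\max(n_a(x)-2,0)$.
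\end{proof}

Let $S$ be a nonempty set of vertices of the same color $c$, and let $B$ be a set
of colors with $c\notin B$. We say that $S$ is \DEF{$B$-removable} if all but at
most one of the vertices in $S\cup\varphi^{-1}(B)$ can be properly colored with
colors from $B$. In this case, $Q(S,B)$ denotes the set of rich vertices whose
label is not in $B\cup\{c\}$ and that have no neighbor of color $c$ outside $S$.
Any one class of $Q(S,B)$ can take the color $c$ once $S$ has given it up.
Therefore,
\begin{equation}
\label{eq:hered}
  \hbox{every class of $Q(S,B)$ is a single hole or is $(B\cup\{c\})$-removable.}
\end{equation}
If $u$ is a colored vertex, then $\{u\}$ is $\emptyset$-removable. We write
$P(u)=Q(\{u\},\emptyset)$. By Lemma~\ref{lemma-degree}, this is the set of rich
vertices $x$ with $x\to u$.

\begin{lemma}
\label{lemma-clique}
Let $S$ be $B$-removable, where $|B|\le2$.
\begin{itemize}
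\item[\rm (a)] Vertices in distinct classes of $Q(S,B)$ are adjacent. In
particular, $Q(S,B)$ has at most $\omega$ classes.
\item[\rm (b)] If $S$ contains a rich vertex, then $|Q(S,B)|\le2\Delta$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $c$ be the color of $S$. We first observe the following.
\begin{itemize}
\item[$(*)$] Suppose that two rainbow paths have disjoint sets of labels, avoid
the colors in $B\cup\{c\}$, and end at vertices $x$ and $y$ that have no neighbor
of color $c$ outside $S$. Then $x$ and $y$ are adjacent.
\end{itemize}
Otherwise, shift both paths, recolor $S\cup\varphi^{-1}(B)$ with colors from $B$,
and give $x$ and $y$ the color $c$. This loses at most one colored vertex and
gains two, a contradiction.

Independently for each label, put it in $A$ with probability $\frac1{100}$, in
$A'$ with probability $\frac1{100}$, and in neither set otherwise. The sets $A$
and $A'$ are disjoint, and each is distributed as $A_{1/100}$. For rich vertices
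$x$ and $y$, let $\mathcal E(x,y)$ be the event that $r(x,A)=r(y,A')=1$, that
$A\cup A'$ is disjoint from $B\cup\{c\}$, and that $\varphi(x)\notin A'$ and
$\varphi(y)\notin A$. Its probability is at least
$1-\frac25-\frac8{100}>\frac12$. If $x$ and $y$ lie in distinct classes of
$Q(S,B)$, this event provides two paths as in $(*)$. This proves (a).

For (b), fix a rich vertex $x\in S$ and assume that $Q(S,B)\ne\emptyset$. For
some choice of $A$ and $A'$, the event $\mathcal E(x,y)$ holds for at least half
of the vertices $y\in Q(S,B)$. Let $w$ precede $x$ on a path witnessing
$r(x,A)=1$. The part of this path ending at $w$ has all its labels in $A$, and
$x$ is the only neighbor of $w$ of color $c$. By $(*)$, $w$ is adjacent to all
these vertices $y$. Hence $\frac12|Q(S,B)|\le\Delta$.
\end{proof}

\section{Random walks from uncolored vertices}
\label{sect:walks}

We start a random walk at each hole. At a rich vertex, the walk follows an
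outgoing arc chosen uniformly at random. At a vertex that is not rich, it
\DEF{stops}. The coloring $\varphi$ stays fixed, and the walk may repeat vertices
and colors. The \DEF{mass} of an event is the sum, over all holes $v$, of the
probability that the event occurs for the walk started at $v$. Let $f_i(x)$ be
the mass of the event that the walk makes at least $i$ steps and is at $x$ after
step $i$. Put
$$
  \lambda=1+\frac{s}{8\sigma}\qquad\hbox{and}\qquad g(x)=\sum_{i\ge0}\lambda^if_i(x).
$$
For a set $S$ of vertices, $g(S)$ stands for $\sum_{x\in S}g(x)$, and similarly
for other functions.

If every set $P(u)$ were a clique, the next lemma would follow at once from
$|P(u)|\le\omega<\sigma$. But $P(u)$ may contain many vertices of the same color.
We show that this is compensated by the last term in Lemma~\ref{lemma-degree}.

\begin{lemma}
\label{lemma-visits}
We have $g(x)\le1$ for every vertex $x$. Moreover, $g(Y)\le3$ for every colored
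vertex $u$ and every class $Y$ of $P(u)$.
\end{lemma}

\begin{proof}
It suffices to prove the bounds when the sum defining $g$ is truncated after an
arbitrary fixed number of terms, so we work with such a truncation. For rich $x$,
let $\mu(x)=g(x)/d^+(x)\le g(x)/\sigma$. Then $g=1$ on $U$, and
\begin{equation}
\label{eq:rec}
  g(u)\le\lambda\,\mu(P(u))\quad\hbox{for every colored vertex $u$.}
\end{equation}
Let $m$ be the maximum value of $g$, and let $m'$ be the maximum of $g(Y)$ over
all classes $Y$ of all sets $P(u)$. We will use that
$\lambda^2\le1+\frac{s}{3\sigma}\le\frac43$, and hence
$\lambda^2\omega\le\omega+\frac s3$.

We first show that if $S$ is $B$-removable and $|B|\le2$, then
\begin{equation}
\label{eq:S}
  g(S)\le2\lambda m+3\lambda m'|S|/\sigma .
\end{equation}
The sets $P(y)$, $y\in S$, are pairwise disjoint, and their members either belong
to $Q(S,B)$ or have a label in $B$. Let $k_1\ge k_2\ge\cdots$ be the sizes of the
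classes of $Q(S,B)$, and let $e=\sum_{j\ge2}\max(k_j-2,0)$. At most $2\omega+e$
vertices of $Q(S,B)$ lie outside the first class. Each of them is adjacent to all
classes but its own, so it has at least $\sigma+e$ outgoing arcs by
Lemma~\ref{lemma-degree}. Their total $\mu$-value is thus at most
$m(2\omega+e)/(\sigma+e)\le2m$. At most three labels remain, namely those in $B$
and that of the first class. Each contributes at most $m'/\sigma$ to each
$\mu(P(y))$. Summing (\ref{eq:rec}) over $S$ gives (\ref{eq:S}).

Now let $u$ be a vertex of color $a$, and let $Y$ be a class of $P(u)$ with
$|Y|\ge2$. Let $b$ be its color. By (\ref{eq:hered}), $Y$ is $\{a\}$-removable,
and we write $Q(Y)=Q(Y,\{a\})$. By Lemma~\ref{lemma-clique}, $Q(Y)$ has at most
$\omega$ classes and at most $2\Delta$ vertices. Each of these classes is a single
hole or is $\{a,b\}$-removable, so it satisfies (\ref{eq:S}). Hence
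$g(Q(Y))\le2\lambda\omega m+6\lambda m'\Delta/\sigma$, and
\begin{equation}
\label{eq:Q}
  \lambda\,g(Q(Y))\le\big(2\omega+\tfrac23s\big)m+8m'\Delta/\sigma .
\end{equation}

Let $P(Y)=\bigcup_{y\in Y}P(y)$. No vertex of $P(Y)$ has color $a$. Indeed, the
only vertex of color $a$ with a neighbor in $Y$ is $u$, and $u$ has at least two
neighbors of color $b$. Thus $P(Y)\subseteq Q(Y)$. The vertices of
$Q(Y)\cap P(u)$ are adjacent to all of $Y$ by Lemma~\ref{lemma-clique}(a), so
none of them is in $P(Y)$. By (\ref{eq:rec}),
\begin{equation}
\label{eq:Y}
  g(Y)+\mu\big(Q(Y)\cap P(u)\big)\le\lambda\,g(Q(Y))/\sigma .
\end{equation}
From (\ref{eq:Q}) and (\ref{eq:Y}) we get
$g(Y)\le2m+8m'\Delta/\sigma^2\le2m+m'/100$. The last bound also holds for classes
of size one. It follows that $m'\le3m$. Since $24\Delta/\sigma+3\le s$ by
(\ref{eq:standing}), we conclude that
\begin{equation}
\label{eq:two}
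  g(Y)+\mu\big(Q(Y)\cap P(u)\big)+\mu(Y)
  \le\frac{2\omega+\frac23s+24\Delta/\sigma+3}{\sigma}\,m\le2m .
\end{equation}

Finally, let $u$ be any colored vertex, let $M=\mu(P(u))$, and let
$Y_1,\dots,Y_k$ be the classes of $P(u)$ of size at least two. A vertex of
$P(u)\setminus(Y_i\cup Q(Y_i))$ is adjacent to all of $Y_i$ and to a further
vertex of that color. So it has at least three neighbors of that color, and
Lemma~\ref{lemma-degree} gives
$$
  g(P(u))=\sum_{x\in P(u)}\mu(x)d^+(x)\ge
  \sigma M+\sum_{i=1}^k\Big(M-\mu(Y_i)-\mu\big(Q(Y_i)\cap P(u)\big)\Big).
$$
On the other hand, $P(u)$ has at most $\omega-k$ classes of size one, so
$g(P(u))\le(\omega-k)m+\sum_{i=1}^k g(Y_i)$. Together with (\ref{eq:two}), these
inequalities yield $(\sigma+k)M\le(\omega+k)m$. As $k\le\omega\le\sigma$,
$$
  g(u)\le\lambda M\le\Big(1+\frac s{8\sigma}\Big)\Big(1-\frac s{2\sigma}\Big)m<m .
$$
Hence the maximum of $g$ is attained at a hole. Thus $m=1$ and $m'\le3$.
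\end{proof}

Lemma~\ref{lemma-visits} implies that the walks together visit each vertex at
most once in expectation, and use each arc at most $1/\sigma$ times in
expectation. In particular, each walk stops with probability one. We say that a
walk is \DEF{confined} to a set $Z$ if all its vertices except possibly the first
belong to $Z$.

\begin{lemma}
\label{lemma-escape}
For every $Z\subseteq V(G)$, the mass of the walks confined to $Z$ is at most
$2000|Z|/\sigma$.
\end{lemma}

\begin{proof}
Along a walk that stops, $\rho$ drops from $1$ to less than $\frac45$. By
Lemma~\ref{lemma-infl}, the sum of $I_{\varphi(u)}(x)+I_{\varphi(x)}(u)$ over its
steps $x\to u$ is at least $\frac15$. For a walk confined to $Z$, each nonzero term
in this sum has the form $I_a(z)$ with $z\in Z$.

Fix $z\in Z$ and $a\in\Lambda$. The term $I_a(z)$ occurs when a walk leaves $z$
along the arc of color $a$, or enters $z$ from a vertex with label $a$. By
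Lemma~\ref{lemma-visits}, the expected number of such steps over all walks is at
most $1/\sigma+3/\sigma$. As $\sum_aI_a(z)\le100$, the mass in question is at most
$5\cdot100\cdot4|Z|/\sigma$.
\end{proof}

\section{Short systems of paths}
\label{sect:paths}

We next show that any large set of holes can reach many well-spread vertices
along few arcs, without clashing with a given small set of arcs. In this section
and in Lemma~\ref{lemma-settle}, $L$ is a number satisfying one of the following
conditions:
\begin{itemize}
\item[(A)] $L=18T\Delta/\sigma$;
\item[(B)] $L=\lceil 8T\sigma/s\rceil$ and $L^2\le\sigma$.
\end{itemize}
In both cases, $L\ge T$.

\begin{lemma}
\label{lemma-paths}
Let $n$ be a positive integer. Let $U'$ be a set of at least\/
$10^5nL\Delta/\sigma$ holes, $F'$ a set of at most $nL$ arcs, and $X'$ a set of
at most $n$ vertices. Then there exist a set $F$ of at most $nL$ arcs and a set
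$X$ of $n$ vertices such that
\begin{itemize}
\item[\rm (a)] no arc of $F$ clashes with another arc of $F$ or with an arc of
$F'$,
\item[\rm (b)] each vertex of $X$ is the end of a path in $F$ that starts in
$U'$, and
\item[\rm (c)] $X$ is disjoint from $X'\cup N(X')$, and every vertex of $G$ has
at most $T$ neighbors in $X$.
\end{itemize}
\end{lemma}

\begin{proof}
We construct $F$ and $X$ in rounds, starting with empty sets and stopping when
$|X|=n$. The \DEF{price} of a vertex $z$ is $\sum_{y\in N(z)}2^{|N(y)\cap X|}$.
Let $Z$ consist of $X\cup X'\cup N(X')$ and of all vertices whose price exceeds
$2\Delta$. This set can only grow. We will add to $X$ only vertices outside the
current set $Z$. Then $2^{|N(y)\cap X|}\le4\Delta$ holds for all $y$ at all
times, which ensures (c).

Adding a vertex to $X$ increases $\Phi=\sum_{y\in V(G)}(2^{|N(y)\cap X|}-1)$ by
its price, so $\Phi\le2\Delta n$. If the price of $z$ exceeds $2\Delta$, then the
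neighbors of $z$ contribute more than $\Delta$ to $\Phi$. Hence there are at most
$\Phi$ such vertices, and
$$
  |Z|\le n+(\Delta+1)n+2\Delta n\le4\Delta n .
$$

Call an arc \DEF{blocked} if it clashes with an arc of $F\cup F'$. We consider
only the walks started in $U'$, and we put $D=nL\Delta/\sigma$. Thus the total
mass of these walks is $|U'|\ge10^5D$. As long as $|F|\le nL$,
Lemmas~\ref{lemma-escape} and~\ref{lemma-visits} bound the mass of the following
events.
\begin{itemize}
\item[(E1)] The walk is confined to $Z$. The mass is at most $8000D$.
\item[(E2)] The walk uses a blocked arc. The mass is at most
$2\Delta\cdot2nL/\sigma=4D$.
\end{itemize}

Suppose first that (B) holds. Since $\lambda\ge2^{s/(8\sigma)}$, we have
$\lambda^L\ge4\Delta$. So the mass of the walks that are in $Z$ after step $L$ is
at most $|Z|\lambda^{-L}\le n\le D$. The arcs leaving a rich vertex have at least
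$\sigma$ distinct colors, so a walk repeats a color in its first $L$ steps with
probability at most $L^2/(2\sigma)\le\frac12$. Hence some walk avoids these two
events as well as (E1) and (E2). It has an initial segment with between $1$ and
$L$ arcs that is a rainbow path, has no blocked arc, and ends outside $Z$. We add
the arcs of this segment to $F$ and its last vertex to $X$. After $n$ rounds we
are done.

Suppose now that (A) holds. A walk may need many steps to leave $Z$, so we will
keep only a short part of it and attach this part to the arcs already chosen.
For this purpose we maintain a set of \DEF{hubs}, which is initially empty.
Each hub is the end of a path in $F$ starting in $U'$, and it has
$\lceil\sigma/2\rceil$ \DEF{reserved} outgoing arcs with heads in $Z$. Reserving an
arc does not put it in $F$. We use the following terms.
\begin{itemize}
\item A vertex is \DEF{crowded} if it is adjacent to more than $\sigma/(100T)$
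hubs. A hub is \DEF{busy} if it is adjacent to more than $\sigma/10$ hubs.
\item A reserved arc is \DEF{live} if it is not blocked and its tail is not busy.
A vertex is \DEF{live} if it is the head of a live arc.
\item An arc is \DEF{fresh} if it is not blocked and its head is a vertex of $Z$
that is not live. A rich vertex is \DEF{promising} if at least half of its
outgoing arcs are fresh.
\end{itemize}
Each round adds at most $T$ arcs to $F$, and creates either a new hub or a new
vertex of $X$. Let $h$ be the current number of hubs. We will check that after
each round
\begin{equation}
\label{eq:hubs}
  T(h+n)\le nL .
\end{equation}
This implies that $|F|\le nL$ throughout, and that the construction ends.

Let us describe a round, assuming that (\ref{eq:hubs}) holds at its start. In
addition to (E1) and (E2), consider the following events. Their mass is bounded
using the fact that each vertex is visited at most once in expectation.
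\begin{itemize}
\item[(E3)] The walk visits a crowded vertex. The mass is at most the number of
crowded vertices, which is at most $100Th\Delta/\sigma\le100D$.
\item[(E4)] Starting from a vertex of $Z$, the walk uses $T-2$ consecutive fresh
arcs whose tails are not promising. The mass is at most $|Z|2^{2-T}\le4n\le4D$.
\item[(E5)] The walk moves from a vertex of $Z$ to a vertex whose color occurs
among the preceding $T$ vertices of the walk. The mass is at most
$|Z|T/\sigma\le4D$.
\end{itemize}
Some walk $x_0,x_1,\dots$ avoids all five events. By (E1), there is a least
$j\ge1$ such that $x_j$ is outside $Z$ or is promising. Let $i\le j$ be the
largest index such that $x_i$ is live, and let $i=0$ if there is none. The arcs
between $x_{i+1}$ and $x_{j-1}$ are fresh, and their tails are vertices of $Z$
that are not promising. So (E4) gives $j-i\le T-1$.

Take the arcs of the walk from $x_i$ to $x_j$, preceded, if $i>0$, by a live arc
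with head $x_i$. These are at least one and at most $T$ arcs. None of them is
blocked, and by (E5) their colors are distinct. If $x_j\notin Z$, we add $x_j$ to
$X$. Otherwise, we make $x_j$ a hub and reserve $\lceil\sigma/2\rceil$ of its fresh
outgoing arcs. (It was not a hub before, since all arcs entering a hub are
blocked.) In both cases, we then add the chosen arcs to $F$. Conditions (a) and
(b) are preserved, and $x_j$ is the end of a path in $F$ starting in $U'$.

It remains to verify (\ref{eq:hubs}). A reserved arc that ceases to be live never
becomes live again, and an arc is reserved only when its head is not live. Hence
the live arcs have distinct heads, and there are at most $|Z|$ of them.

By (E3), no hub was crowded when it was created. So the hubs span at most
$h\sigma/(100T)$ edges of $G$, and at most $h/10$ of them are busy. An arc added
to $F$ blocks at most one live arc with the same head, and at most one live arc
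at each hub adjacent to its tail. The tails of the arcs added in a round were not
crowded at its start, except possibly for one, which was a hub that was not busy.
Allowing for the hub created in the round itself, a round therefore blocks at
most
$$
  \frac{\sigma}{10}+T\cdot\frac{\sigma}{100T}+2T\le\frac\sigma8
$$
live arcs. Here we used that $\sigma\ge\sqrt\Delta$ and that $\Delta$ is large.
There have been at most $h+n$ rounds, so counting live arcs gives
$$
  4\Delta n\ge\frac9{10}h\cdot\frac\sigma2-(h+n)\frac\sigma8
  \ge\frac{h\sigma}4-\frac{n\sigma}8 .
$$
Thus $h+n\le16\Delta n/\sigma+\frac32n\le18\Delta n/\sigma$, which is
(\ref{eq:hubs}).
\end{proof}

\section{Chromatic number, cliques and maximum degree}
\label{sect:main}

Shifting a path changes the arcs, and may destroy other paths that we intend to
shift later. Condition (a) of Lemma~\ref{lemma-paths} lets us protect those
paths. This is what makes the following bound independent of the order of $G$.

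\begin{lemma}
\label{lemma-settle}
Assume that\/ {\rm(\ref{eq:standing})} holds and that $L$ satisfies\/ {\rm(A)} or\/
{\rm(B)}. Then $\chi(G)\le q+K$, where $K=\lceil2\cdot10^5\,TL\Delta/\sigma\rceil$.
\end{lemma}

\begin{proof}
Consider pairs $(\varphi,W)$, where $\varphi$ is a maximum partial $q$-coloring
and $W$ is a set of its holes with $\chi(G[W])\le K$. Call such a pair
\DEF{optimal} if $|W|$ is as large as possible. We are done if $W$ contains all
holes for some optimal pair, so suppose that this is not the case.

A \DEF{scheme} consists of an optimal pair $(\varphi,W)$, a hole $v_0\notin W$,
vertex sets $X_0=\{v_0\},X_1,\dots,X_k$, and pairwise disjoint sets
$F_1,\dots,F_k$ of arcs with respect to $\varphi$, where $k\ge0$. Writing
$W_i=W\cap N(X_i)$, we require that no two distinct arcs of
$F_1\cup\dots\cup F_k$ clash, and that for $1\le i\le k$:
\begin{itemize}
\item $|X_i|=2^i$ and $|F_i|\le2^iL$;
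\item each vertex of $X_i$ is the end of a path in $F_i$ that starts in
$W_{i-1}$;
\item $X_i$ is disjoint from $X_j\cup N(X_j)$ for all $j<i$, and every vertex of
$G$ has at most $T$ neighbors in $X_i$.
\end{itemize}
A scheme with $k=0$ exists, and there are only finitely many schemes. Choose one
for which the sequence $(|W_0|,|W_1|,\dots,|W_k|,\infty)$ is lexicographically
smallest.

Suppose first that each vertex of $X_k$ has at least $K$ neighbors in $W$. Then
$|W_k|\ge2^kK/T\ge10^5\cdot2^{k+1}L\Delta/\sigma$. We apply
Lemma~\ref{lemma-paths} with $n=2^{k+1}$, $U'=W_k$, $F'=F_1\cup\dots\cup F_k$ and
$X'=X_0\cup\dots\cup X_k$. It provides sets $F_{k+1}$ and $X_{k+1}$ that extend
the scheme. The extended scheme has a smaller sequence, a contradiction.

Hence some $z\in X_k$ has fewer than $K$ neighbors in $W$, and so
$\chi(G[W\cup\{z\}])\le K$. If $k=0$, then $z=v_0$ is a hole, contrary to the
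optimality of $(\varphi,W)$. So $k\ge1$, and $F_k$ contains a path from some
$v\in W_{k-1}$ to $z$. We have $z\ne v$, as $z\notin N(X_{k-1})$. Let $\varphi'$
be obtained by shifting this path, and let $W'=(W\setminus\{v\})\cup\{z\}$. By
Lemma~\ref{lemma-shift}, $(\varphi',W')$ is an optimal pair, and $v_0$ is a hole
of $\varphi'$ outside $W'$.

Let $j\le k-1$ be the least index with $v\in W_j$. Since $z$ has no neighbor in
$X_0\cup\dots\cup X_j$, we have $W'\cap N(X_i)=W_i$ for $i<j$, and
$W'\cap N(X_j)=W_j\setminus\{v\}$. Consider an arc $x\to u$ of
$F_1\cup\dots\cup F_j$. It clashes with no arc of the shifted path. So $u$ keeps
its color, and no other neighbor of $x$ receives this color. Thus $x\to u$ is an
arc of the same color with respect to $\varphi'$. It follows that
$(\varphi',W')$, $v_0$, $X_0,\dots,X_j$ and $F_1,\dots,F_j$ form a scheme. Its
sequence is $(|W_0|,\dots,|W_{j-1}|,|W_j|-1,\infty)$, which is again a
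contradiction.
\end{proof}

We can now prove the main result.

\begin{theorem}
\label{thm-main}
There is a constant $C$ such that every graph $G$ with maximum degree
$\Delta\ge2$ and clique number $\omega$ satisfies
$$
  \chi(G)\le\tfrac12(\Delta+\omega)+C\,\big(\tfrac\Delta\omega\big)^2\log^2\Delta .
$$
\end{theorem}

\begin{proof}
Since $\chi(G)\le\Delta+1$ and $\Delta/\omega\ge\frac12$, we may assume that
$\Delta$ is large. Let $q$ be the least integer such that
$s=2q-\Delta-2-\omega\ge1000\Delta/\omega$. Then
$q\le\frac12(\Delta+\omega)+500\Delta/\omega+2$. If $\sigma>\Delta$, then
$q>\Delta+1\ge\chi(G)$ and we are done. Otherwise (\ref{eq:standing}) holds,
because $\sigma\ge\omega$. Lemma~\ref{lemma-settle}, with $L$ as in (A), gives
$\chi(G)\le q+O(T^2\Delta^2/\sigma^2)\le q+O(T^2\Delta^2/\omega^2)$.
\end{proof}

When $\omega$ is much smaller than $\Delta$, it is better to take a larger value
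of $s$ and to use (B).

\begin{theorem}
\label{thm-all}
There is a constant $C$ such that every graph $G$ with maximum degree
$\Delta\ge2$ and clique number $\omega$ satisfies
$$
  \chi(G)\le\tfrac12(\Delta+\omega)+C\sqrt\Delta\,\log\Delta .
$$
\end{theorem}

\begin{proof}
Let $q$ be the least integer such that $s\ge32T\sqrt\Delta$. As before, we may
assume that $\Delta$ is large and that $\sigma\le\Delta$. Since
$s\sigma\ge s^2\ge1000\Delta$, (\ref{eq:standing}) holds. The number
$L=\lceil8T\sigma/s\rceil$ satisfies
$L\le9T\sigma/s\le\sigma/\sqrt\Delta\le\sqrt\sigma$, so (B) holds as well. By
Lemma~\ref{lemma-settle},
$\chi(G)\le q+O(T^2\Delta/s)=\frac12(\Delta+\omega)+O(T\sqrt\Delta)$.
\end{proof}

Reed \cite{R} proved that there is $\delta>0$ such that
Conjecture~\ref{conj:Reed} holds whenever $\Delta$ is sufficiently large and
$\omega\ge(1-\delta)\Delta$. This allows us to absorb the error term into the
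coefficient in (\ref{eq:convex}).

\begin{corollary}
\label{cor-convex}
There is a constant $C'$ such that every graph of sufficiently large maximum
degree $\Delta$ satisfies\/ {\rm(\ref{eq:convex})} with
$\alpha=\frac12-C'\Delta^{-1/2}\log\Delta$.
\end{corollary}

\begin{proof}
We have
$$
  (1-\alpha)(\Delta+1)+\alpha\,\omega=
  \tfrac12(\Delta+\omega+1)+\big(\tfrac12-\alpha\big)(\Delta+1-\omega),
$$
and the last term is nonnegative. If $\omega\ge(1-\delta)\Delta$, the claim
follows from Reed's result. Otherwise the last term is at least
$C'\delta\sqrt\Delta\,\log\Delta$, and the claim follows from
Theorem~\ref{thm-all} with $C'=C/\delta$.
\end{proof}

\end{document}
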